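\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\Oh}{\widehat{O}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\whp}{\textit{whp}}

\title{Implicit Shortcuts for\\ Write-Efficient Connectivity Algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When a write to memory costs $\omega$ times as much as a read, the best known construction of a connectivity oracle for a sparse graph takes $O(m\sqrt{\omega})$ work. That bound, due to Ben-David et al., comes from a linear tradeoff: dividing the number of writes by $k$ multiplies the number of reads by $k$. We almost eliminate this tradeoff. For $k\ge\log n$ we use $O(m/k)$ writes and $mk^{o(1)}\log n$ other operations to construct oracles for connectivity and 2-edge-connectivity, and for biconnectivity if the degree is bounded. The answers are correct with high probability. The total work becomes $m\,\omega^{o(1)}\log n$, which improves on $O(m\sqrt\omega)$ whenever $\omega\ge\log^{2+\varepsilon}n$.

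The main tool is a network of \emph{implicit shortcuts}, never stored, in which every vertex is at effective resistance $k^{o(1)}$ from each of its $k$ nearest vertices. Applied recursively, the same tool decides undirected $s$-$t$ connectivity in $m^{1+o(1)}$ time and $n^{o(1)}$ space. The best previous time for space $n/k$ was $\widetilde O(m+nk)$.
\end{abstract}

\section{Introduction}\label{sec:intro}

In several nonvolatile memory technologies, changing a stored value takes much more time and energy than inspecting it. The Asymmetric RAM~\cite{aram} models this by charging $\omega\gg1$ for a write to main memory and $1$ for any other operation. In this model even breadth-first search (BFS) is expensive on a sparse graph, because it writes once per vertex.

Ben-David, Blelloch, Fineman, Gibbons, Gu, McGuffey and Shun~\cite{source} showed that most of these writes can be avoided. Given read-only access to a bounded-degree graph, they build oracles for connectivity and biconnectivity with $O(n/k)$ writes and $O(nk)$ other operations. Balancing at $k=\sqrt\omega$ gives their main result, a construction with $O(m\sqrt\omega)$ work. The same linear tradeoff appears in the older study of small-space algorithms, where the best time for undirected $s$-$t$ connectivity in space $n/k$ has been $\widetilde O(m+nk)$~\cite{bkru,kosowski}. Both approaches store information for a sample of one vertex in $k$, and both lose a factor $k$ in finding out which sampled vertices are connected. A BFS from every edge costs $k$ per edge, while a random walk needs $k^2$ steps to cross a path of length $k$.

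This paper reduces the factor $k$ to $k^{o(1)}\log n$. Table~\ref{tbl:results} compares the bounds.

\begin{table}[t]
\centering\small
\begin{tabular}{l|ccc|cc}\toprule
&\multicolumn{3}{c|}{Construction}&\multicolumn{2}{c}{Query}\\
&Writes&Other operations&Total work&Connectivity&Biconnectivity\\\midrule
\cite[Thm.~1]{source}&$O(n)$&$O(n)$&$O(n\omega)$&$O(1)$&$O(1)$\\
\cite[Thm.~2]{source}&$O(n/\sqrt\omega)$&$O(n\sqrt\omega)$&$O(n\sqrt\omega)$&$O(\sqrt\omega)$&$O(\omega)$\\
Here, $k=\sqrt\omega$&$O(n/\sqrt\omega)$&$n\,\omega^{o(1)}\log n$&$O(n\sqrt\omega)$&$O(\sqrt\omega)$&$O(\sqrt\omega\log n)$\\
Here, $k=\omega/\log n$&$O(n\log n/\omega)$&$n\,\omega^{o(1)}\log n$&$n\,\omega^{o(1)}\log n$&$O(\omega/\log n)$&$O(\omega)$\\\bottomrule
\end{tabular}
\caption{Expected costs on bounded-degree graphs, for $\log^{2+\varepsilon}n\le\omega\le n$. The oracles in the last two rows are correct with high probability.}\label{tbl:results}
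\end{table}

\paragraph{Oracles with few writes and few reads.}
We link two vertices whenever each is among the nearest vertices of the other, at a number of different scales. Either endpoint can find such a link by BFS, so a random walk can use the links without storing them and still be reversible. Links at large scales are expensive to find and are used rarely. We prove that walks on this network connect the sampled vertices in almost linear total time. We then reduce biconnectivity to two connectivity computations and some local searches.

\begin{theorem}\label{thm:main}
Let $G$ have bounded degree and let $\log n\le k\le n$. Oracles for connectivity, spanning forest and biconnectivity can be constructed with $O(n/k)$ expected writes and
\[
n\log n\cdot 2^{O(\sqrt{\log k\,\log\log k})}
\]
expected operations, using $O(k\log n)$ words of symmetric memory. With high probability all answers are correct. Every query takes $O(k\log n)$ operations and no writes, and a connectivity query takes $O(k)$ expected operations.

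For graphs of arbitrary degree the same holds for connectivity, bridge and 2-edge-connectivity queries, with $O(m/k)$ writes and $m\log n\cdot2^{O(\sqrt{\log k\log\log k})}$ operations.
\end{theorem}

For $\log^2n\le\omega\le n$, the choice $k=\lceil\omega/\log n\rceil$ gives total work $m\,\omega^{o(1)}\log n$, with $O(\omega)$ query time and $O(\omega)$ symmetric memory. Connectivity queries are then slower than in~\cite{source}. This cannot be avoided: Appendix~\ref{sec:lower} shows that $O(n/k)$ writes force query time $\Omega(k/\log n)$. The connectivity oracle can also be built in parallel with the same work and depth $\omega^{1+o(1)}\log^{O(1)}n$ (Theorem~\ref{thm:parallel}), compared with $O(\omega^{3/2}\log^3n)$ in~\cite{source}.

Our oracles are Monte Carlo, and we obtain no improvement in work when $\omega=O(\log^2n)$. The biconnectivity construction is sequential and needs bounded degree. On sufficiently dense graphs the $O(m+\omega n)$ construction of~\cite{source} remains the best choice.

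\paragraph{Connectivity with no writes.}
For a single pair of vertices, the sample need not be stored at all. We fix the random choices of the walks by a hash function, so that a walk can be retraced from either end. The walks then form the edges of a smaller implicit graph, to which the construction applies again.

\begin{theorem}\label{thm:space}
Undirected $s$-$t$ connectivity can be decided in time $m\cdot\Gamma$ and total working space $\Gamma$, where
\[
\Gamma=2^{O((\log n)^{2/3}(\log\log n)^{1/3})}=n^{o(1)}.
\]
The algorithm is randomized, has one-sided error, and is correct with high probability.
\end{theorem}

With $\Gamma$ words of symmetric memory, this algorithm never writes to main memory.

\section{Preliminaries and Related Work}

The input $G=(V,E)$ is undirected, with $n$ vertices and $m$ edges. We assume that $n$ is large and that $\Omega(n)\le m\le n^{O(1)}$. Parallel edges are allowed and self-loops are ignored. The graph is given by read-only adjacency arrays. As in~\cite{source}, when degrees are unbounded we assume that an array entry gives the position of the same edge at its other endpoint. Until Section~\ref{sec:unbounded} the maximum degree is a constant $\Delta$. Distance in $G$ is written $d(u,v)$. A \emph{block} (biconnected component) is a class of edges, two edges being equivalent if they lie on a common cycle. We write \whp{} for probability $1-n^{-c}$, where the constant $c$ can be made as large as desired.

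Name a walk by the array positions it uses, and order walks by length and then lexicographically. The least walk from $u$ to $v$ is the \emph{canonical path}. Its subpaths are canonical. A BFS from $u$ that reads each array in order finds the canonical paths from $u$, and lists the vertices in the order of these paths. We call this the \emph{BFS order} of $u$.

\paragraph{Computation models.}
The Asymmetric RAM~\cite{aram} has a large memory, in which a write costs $\omega$, and a small \emph{symmetric} memory. All other operations have unit cost, including drawing a random integer. Words have $\Theta(\log n)$ bits, and ``writes'' means writes to the large memory. The Asymmetric NP model~\cite{anp} is the fork-join version, in which each task has its own symmetric memory. Its work is the total cost, and its depth is the cost of the most expensive chain of dependent operations.

We implement dictionaries by hashing and charge $O(1)$ per access. A BFS that lists $q$ vertices thus takes $O(q)$ operations, $O(q)$ symmetric memory and no writes.

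\paragraph{Related work.}
To our knowledge the bounds of~\cite{source} have not been improved. The later semi-asymmetric algorithms of Dhulipala et al.~\cite{sage} allow $O(n)$ words of symmetric memory. We take from~\cite{source} the form of the oracle, in which a query finds a sampled center by BFS with consistent tie-breaking.

Broder, Karlin, Raghavan and Upfal~\cite{bkru} introduced the method of joining sampled landmarks by random walks and recording the results in a union-find structure. Their tradeoff was improved by Feige~\cite{feige}, and then by Kosowski~\cite{kosowski}, who used Metropolis walks. Kosowski's is the best static bound reported in the recent study of the dynamic problem by Aryanfard et al.~\cite{dynamic}. Apers et al.~\cite{apers} removed the tradeoff for quantum algorithms. Edmonds~\cite{edmonds} proved a superlinear time bound for graph automata, but only in space much smaller than ours.

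Our hierarchy of scales, and the induction in Lemma~\ref{lem:hops}, are modeled on the emulators of Thorup and Zwick~\cite{tz} and their analysis as hopsets by Huang and Pettie~\cite{hp}. In those graphs an edge may be discoverable from only one of its endpoints, whereas a reversible walk needs both. Weighting links by rank in the distance order appears in the small-world model of Liben-Nowell et al.~\cite{rank}. Section~\ref{sec:space} uses three further known ideas: recursion on landmarks~\cite{br}, reversible implicit graphs whose edges are walks~\cite{rv}, and revealing random choices from a stack at each vertex~\cite{wilson}.

\section{Implicit Shortcuts}\label{sec:shortcuts}

Fix a sufficiently large integer $K$, and put
\[
g=\big\lceil2^{\sqrt{\log K\log\log K}}\big\rceil,\qquad L=\lceil\log_gK\rceil,\qquad q=\lceil10\ln K\rceil,\qquad h=(3q)^L .
\]
Then $\Delta<g\le K$. The notation $\Oh(\cdot)$ hides a factor $2^{O(\sqrt{\log K\log\log K})}$, so $g$, $L$ and $h$ are all $\Oh(1)$.

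For $0\le i\le L$ let $K_i=\min(g^i,K)$. Let $N_i(v)$ consist of the first $K_i$ vertices in the BFS order of $v$, or the whole component of $v$ if it is smaller. Thus $N_0(v)=\{v\}$ and $K_L=K$.

\begin{definition}[shortcut network]
Distinct vertices $u,v$ are \emph{$i$-mutual} if $u\in N_i(v)$ and $v\in N_i(u)$. The \emph{conductance} $c(u,v)$ is the sum of $1/K_{i-1}^2$ over all $i\in\{1,\dots,L\}$ for which $u,v$ are $i$-mutual. The \emph{energy} of $f:V\to\mathbb R$ is
\[
\En(f)=\sum_{\{u,v\}}c(u,v)\,(f(u)-f(v))^2 .
\]
\end{definition}

Adjacent vertices are $1$-mutual, because $K_1>\Delta$. The network therefore has the same components as $G$.

\begin{theorem}\label{thm:shortcuts}
There is a Markov chain on $V$, the \emph{shortcut walk}, with the following properties.
\begin{enumerate}
\item[(a)] It moves from $v$ to $u\ne v$ with probability $c(u,v)/\sigma$, where $\sigma\le2g$ does not depend on $u$ or $v$.
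\item[(b)] A step from any vertex takes $\Oh(1)$ operations in expectation and $O(K)$ at most. It uses $O(K)$ symmetric memory and no writes.
\item[(c)] If $y\in N_L(x)$, then $|f(x)-f(y)|\le h\sqrt{\En(f)}$ for every $f$.
\end{enumerate}
\end{theorem}

Part (c) says that the effective resistance between $x$ and $y$ is at most $h^2$. The difficulty is that $x$ may be very late in the BFS order of $y$, for example when $x$ lies on a long path that leads into an expander containing $y$. We get around this by approaching $y$ in steps that shrink geometrically. The argument is needed again in Section~\ref{sec:space}, so we state it separately.

\begin{definition}[shortcut graph]
A graph $H$ on $V$ is a \emph{shortcut graph} if the following holds for all $1\le i\le L$ and all vertices $z,z'$. If $N_{i-1}(z)$ and $N_{i-1}(z')$ are disjoint sets of size $K_{i-1}$, and every pair between them is $i$-mutual, then $H$ has an edge between the two sets.
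\end{definition}

The case $i=1$ shows that $H$ contains every edge of $G$.

\begin{lemma}\label{lem:hops}
If $H$ is a shortcut graph and $y\in N_L(x)$, then $d_H(x,y)\le h$.
\end{lemma}

\begin{proof}
Let $r_i(v)$ be the least $r$ such that at least $K_i$ vertices are within distance $r$ of $v$, or $\infty$ if there is none. For $u,v$ in the same component we have
\begin{equation}\label{eq:radius}
r_i(u)\ge r_i(v)-d(u,v),\qquad d(u,v)<r_i(v)\ \Rightarrow\ u\in N_i(v)\ \Rightarrow\ d(u,v)\le r_i(v).
\end{equation}
We prove by induction on $i$ that if $x,y$ are connected and $d(x,y)\le r_i(x)$, then $d_H(x,y)\le(3q)^i$. This is trivial for $i=0$, since $r_0=0$, and the case $i=L$ gives the lemma.

Let $i\ge1$ and fix a shortest path from $x$ to $y$. It has fewer than $K$ edges. We move along it from $x$. At a vertex $z$ with $\delta=d(z,y)\ge1$, we advance by $\ell=\max(1,\lfloor\delta/5\rfloor)$ edges to a vertex $z'$. Since $\ell\ge\delta/10$ and $0.9^qK<1$, we reach $y$ in at most $q$ moves. It suffices to show that $d_H(z,z')\le3(3q)^{i-1}$.

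If $\ell=1$, then $z,z'$ are adjacent in $H$. If $\ell\le r_{i-1}(z)$ or $\ell\le r_{i-1}(z')$, the induction hypothesis applies directly.

In the remaining case $5\ell\le\delta$, the sets $X=N_{i-1}(z)$ and $Y=N_{i-1}(z')$ have size $K_{i-1}$, and they lie at distance less than $\ell$ from $z$ and $z'$ respectively. Take $u\in X$ and $v\in Y$. Then $d(u,v)<3\ell$, and both vertices are at distance less than $2\ell$ from $z$. By~\eqref{eq:radius}, $r_i(z)\ge r_i(x)-d(x,z)\ge\delta$, and so
\[
\min(r_i(u),r_i(v))>\delta-2\ell\ge3\ell>d(u,v).
\]
Hence $u$ and $v$ are equal or $i$-mutual. It follows that $X$ and $Y$ intersect or are joined by an edge of $H$. By induction, all of $X$ is within $(3q)^{i-1}$ of $z$ in $H$, and all of $Y$ is within $(3q)^{i-1}$ of $z'$. Thus $d_H(z,z')\le2(3q)^{i-1}+1\le3(3q)^{i-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shortcuts}]
Let $\sigma=\sum_{i=1}^LK_i/K_{i-1}^2$, so that $g\le\sigma\le2g$. To take a step from $v$, choose a level $i$ with probability $K_i/(\sigma K_{i-1}^2)$ and a uniformly random $j\in\{1,\dots,K_i\}$. If the BFS order of $v$ has a $j$th vertex $u$, and $v\in N_i(u)$, move to $u$. Otherwise stay at $v$. Each level at which $u,v$ are mutual contributes $1/(\sigma K_{i-1}^2)$ to the probability of moving to $u$, which gives (a).

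A step at level $i$ runs two searches of size at most $K_i$. Its expected cost is $O(L+\sum_iK_i^2/(\sigma K_{i-1}^2))=O(Lg)$, which gives (b).

For (c), let $H$ consist of all pairs $\{u,v\}$ with $(f(u)-f(v))^2\le\En(f)$. Two sets as in the definition of a shortcut graph span $K_{i-1}^2$ distinct pairs, each of conductance at least $1/K_{i-1}^2$. The average of $(f(u)-f(v))^2$ over these pairs is at most $\En(f)$, so one of them is in $H$. Thus $H$ is a shortcut graph, and Lemma~\ref{lem:hops} gives (c).
\end{proof}

Let $U$ be a nonempty set of vertices in one component. An \emph{excursion} from $a\in U$ runs the shortcut walk for at least one step, until it is in $U$ again. We need two standard facts about reversible chains~\cite{lp}.

\begin{lemma}\label{lem:excursion}
(a) The expected lengths of the excursions from the vertices of $U$ sum to the size of the component.

(b) For $A\subseteq U$, let $f(v)$ be the probability that the walk from $v$ visits $U$ and does so first in $A$, counting time $0$. Then $\sum_{a\in A}\Pr[\text{the excursion from $a$ ends outside $A$}]=\En(f)/\sigma$.
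\end{lemma}

\begin{proof}
The chain is symmetric and irreducible on the component, so its stationary distribution $\pi$ is uniform there. Part (a) is Kac's formula $\sum_{a\in U}\pi(a)\,\mathbb E_a[\text{return time to }U]=1$.

For (b), write $\En(f)=\sum_vf(v)\sum_uc(u,v)(f(v)-f(u))$. The inner sum vanishes for $v\notin U$, and $f$ vanishes on $U\setminus A$. For $v\in A$ we have $f(v)=1$, and the inner sum is $\sigma$ times the probability that the excursion from $v$ ends outside $A$.
\end{proof}

\section{Graph Connectivity and Spanning Forest}\label{sec:cc}

Let $\log n\le k\le n$ and $K=\lceil c_0k\ln n\rceil$ for a large constant $c_0$. Since $\log K=\Theta(\log k)$, the factor hidden by $\Oh$ is $2^{O(\sqrt{\log k\log\log k})}$.

\subsection{Centers}

Put each vertex in the set $S$ of \emph{centers} independently with probability $1/k$. A fixed set of $K$ vertices misses $S$ with probability at most $n^{-c_0}$. So \whp{} every $N_L(v)$ of size $K$ contains a center, and we assume this from now on. (If a search contradicts an assumption of this kind, the algorithm halts with failure.) In particular, a component without centers has fewer than $K$ vertices, and a query can explore all of it.

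In the other components let $\rho(v)$ be the first center in the BFS order of $v$. Then $\rho(v)\in N_L(v)$. Finding it takes $O(K)$ operations, and $O(k)$ in expectation over $S$. The \emph{center path} of $v$ is the canonical path from $v$ to $\rho(v)$. It is the least walk from $v$ to $S$, so each of its suffixes is also a center path. As in~\cite{source}, the center paths therefore form one tree for each center $s$, spanning $\rho^{-1}(s)$. It remains to join these trees.

\subsection{Connectivity Oracle in Almost Linear Work}

We keep the centers in a union-find structure with union by size and no path compression. A find takes $O(\log n)$ reads and a union takes $O(1)$ writes. The \emph{color} of a vertex $v$ is the current class of $\rho(v)$. Excursions are taken with respect to the centers of a component.

Starting from singleton classes, the algorithm performs $\lambda=\Theta(\sigma h^2\log n)$ \emph{sweeps}. A sweep does the following for each center $s$.
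\begin{enumerate}
\item Run an excursion from $s$. After every $K$ steps, and at the end, check whether the current vertex has the color of $s$. Keep the positions since the previous check in symmetric memory.
\item If a check fails, use binary search on the stored positions to find a step from $x$ to $y$ such that $x$ has the color of $s$ and $y$ does not. Since $y\in N_L(x)$, a BFS finds a path of fewer than $K$ edges from $x$ to $y$. A second binary search finds an edge of this path with exactly one endpoint of the color of $s$.
\item In that case store the edge as a \emph{link}, merge the classes of its endpoints, and abandon the excursion.
\end{enumerate}
Finally, the algorithm stores with each center the name of its class.

\begin{lemma}\label{lem:correct}
At the end, \whp{}, each class consists of all the centers of one component.
\end{lemma}

\begin{proof}
Only connected centers are merged. Call a class \emph{open} if its component contains another class. For an open class $A$, some edge $\{u,v\}$ has $\rho(u)\in A$ and $\rho(v)\notin A$. Let $f$ be as in Lemma~\ref{lem:excursion}(b). We apply Theorem~\ref{thm:shortcuts}(c) at $u$ and at $v$, and use $c(u,v)\ge1$, to get
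\[
1=f(\rho(u))-f(\rho(v))\le(2h+1)\sqrt{\En(f)} .
\]
So in each sweep, the probabilities that the excursions from $A$ end outside $A$ sum to at least $1/(\sigma(2h+1)^2)$. Here we regard every excursion as run to completion with its own independent coins.

Group the sweeps into rounds of $\lceil\sigma(2h+1)^2\rceil$. If $A$ is open at the start of a round, then with probability at least $1-1/e$ some excursion of that round from $A$ ends outside $A$. In that event $A$ is merged with another class, at the latest by the final check of that excursion. A new class uses up at least two open classes. So each round multiplies the expected number of open classes by at most $e^{-1}+(1-e^{-1})/2<0.7$. After $O(\log n)$ rounds none remains \whp{}.
\end{proof}

\begin{theorem}\label{thm:cc}
Connectivity and spanning forest oracles can be constructed with $O(n/k)$ expected writes, $\Oh(n\log n)$ expected operations and $O(K)$ symmetric memory. They are correct \whp{}. A query takes $O(K)$ operations, and a connectivity query takes $O(k)$ in expectation.
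\end{theorem}

\begin{proof}
There are fewer than $|S|$ merges, so the number of writes is $O(|S|)$. By Lemma~\ref{lem:excursion}(a) a sweep makes at most $n$ steps in expectation, and each step has conditional expected cost $\Oh(1)$. An intermediate check costs $O(K)$ and is charged to the preceding $K$ steps. A final check is made at a center and costs $O(\log n)$, for an expected $O((n/k)\log n)=O(n)$ per sweep. The sweeps thus cost $\Oh(\lambda n)=\Oh(n\log n)$. Finding the links costs $O(|S|K\log K)$, which is also $\Oh(n\log n)$ in expectation.

A connectivity query for $v$ returns the class of $\rho(v)$, or the smallest vertex of the component if it has no center. Each link joins two different classes, so by Lemma~\ref{lem:correct} the links and center paths form a spanning tree of every component with a center. An edge is in this tree exactly when it is a link or is the first edge of the center path of one of its endpoints. In a component without centers we use the BFS tree of the smallest vertex.
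\end{proof}

\subsection{Parallelizing the Connectivity Oracle}

\begin{theorem}\label{thm:parallel}
For $\log n\le\omega\le n$, the connectivity oracle with $k=\lceil\omega\rceil$ can be built in the Asymmetric NP model with $n\,\omega^{o(1)}\log n$ expected work and depth $\omega^{1+o(1)}\log^{O(1)}n$ \whp{}. Each task uses $O(\omega\log n)$ symmetric memory.
\end{theorem}

\begin{proof}
Sample the centers with one task per $k$ vertices, and pack and hash them. Run all $\lambda|S|$ excursions to completion in parallel, write down the two ends of each, and compute the components of the resulting graph on $S$. The proof of Lemma~\ref{lem:correct} shows that these are correct \whp{}. Packing, hashing~\cite{gmv} and connectivity~\cite{ckt} have parallel algorithms with linear expected work and polylogarithmic depth \whp{}. At a cost of $\omega$ per operation they take $O(\omega\lambda n/k)=\Oh(n\log n)$ expected work and $\omega\log^{O(1)}n$ depth.

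It remains to bound the cost of one excursion. The walk from $s$ is independent of $S\setminus\{s\}$, so \whp{} it meets a center among the first $K$ other vertices it visits. Let $v$ be a non-center. Lemma~\ref{lem:excursion}(b) with $U=\{v,\rho(v)\}$, together with Theorem~\ref{thm:shortcuts}(c), shows that the walk from $v$ reaches $\rho(v)$ before returning to $v$ with probability at least $1/(\sigma h^2)$. So \whp{} an excursion visits each vertex $O(\sigma h^2\log n)$ times and has $\Oh(K\log n)$ steps. The levels of the steps are independent, and a step costs $O(K)$ at most and $\Oh(1)$ on average. A Chernoff bound then gives cost $\Oh(K\log n)$ \whp{}.
\end{proof}

\section{Graph Biconnectivity}\label{sec:biconn}

We build an oracle that returns, for any edge, a label identifying its block. The other queries need only the labels of $O(1)$ edges. A vertex is an articulation point if its edges have at least two labels. An edge is a bridge if no other edge at its endpoints has its label. Two vertices lie in a common block if some label occurs at both.

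The plan is to find a set $Z$ of $O(|S|)$ vertices such that every articulation point is in $Z$ or can be dealt with by a local search. One more connectivity oracle, for $G-Z$, then supplies the global information.

\subsection{The Skeleton}

Run the algorithm of Theorem~\ref{thm:cc}. The \emph{skeleton} $T$ is the union of the centers, the links, and the center paths of the endpoints of links. It has one tree in each component with a center, and its leaves are centers. Its \emph{junctions} are the centers, the endpoints of links, and the vertices of degree at least three in $T$. There are $O(|S|)$ junctions, and they cut $T$ into $O(|S|)$ paths called \emph{segments}. A segment is a link or a piece of a center path. In the second case it is canonical, and it can be recomputed in $O(K)$ operations from its lower end (the end farther from the center).

We compute the junctions by inserting the endpoints of links one at a time, storing with each junction the lower ends of the segments below it. To insert $x$, follow its center path to the first junction $z$ found so far. If $z\ne x$ and a stored segment enters $z$ by the same edge, recompute that segment and split it where the two paths meet. Then record the new piece. Each insertion takes $O(K)$ operations and $O(1)$ writes.

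For a segment $P=(p_0,\dots,p_\ell)$, deleting the edges of $P$ leaves each center of its tree on the side of $p_0$ (\emph{left}) or of $p_\ell$ (\emph{right}). Preorder numbers on the stored forest tell us the side in $O(1)$ time.

A \emph{separator} is an inner vertex of a segment whose removal from $G$ disconnects the two ends of that segment. Inner vertices have degree two in $T$, which gives the following fact.
\begin{equation}\label{eq:sep}
\text{\emph{Removing a vertex that is neither a junction nor a separator disconnects no two vertices of $T$.}}
\end{equation}

Our local searches all have one form. For a canonical path $P=(p_0,\dots,p_\ell)$, let $D_i$ consist of $p_i$ and the components of $G-V(P)$ adjacent to $p_i$. The \emph{scan from $j$} lists $D_j$, then the new vertices of $D_{j+1}$, and so on, by running BFS from $p_j,p_{j+1},\dots$ in turn. A canonical path is determined by its ends, so there are at most $n^3$ scans, and none of them depends on $S$. Hence \whp{} \emph{every center-free initial part of a scan has fewer than $K$ vertices}. We assume this too.

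\subsection{Enclosing the Separators}

For a vertex set $Z$, call a component $C$ of $G-Z$ \emph{local} if $|C|<K$ and no two distinct neighbors of $C$ are connected in $G-C$. No cycle can then contain both an edge incident to $C$ and an edge not incident to $C$. So the edges incident to $C$ form a union of blocks, which can be computed in $O(K)$ operations~\cite{ht}.

\begin{lemma}\label{lem:enclose}
With $O(K\log K)$ operations per segment we can choose at most four vertices on each segment so that the following holds. If $Z$ consists of the junctions and the chosen vertices, then every separator outside $Z$ lies in a local component of $G-Z$.
\end{lemma}

\begin{proof}
Let $P=(p_0,\dots,p_\ell)$ be a segment with $\ell\ge2$, and let $0<i<\ell$. If $D_i$ contains a left center, then $p_0$ reaches $p_i$ without using the other inner vertices of $P$. In that case no $p_j$ with $j<i$ is a separator of $P$. Symmetrically, if $D_i$ contains a right center, then no $p_j$ with $j>i$ is a separator of $P$.

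We maintain indices $\alpha<\mu\le\gamma$ such that all separators of $P$ have index in $[\alpha,\gamma]$, and $D_i$ is center-free for $\mu\le i<\gamma$. Initially $\alpha=0$ and $\mu=\gamma=\ell$. While $\mu>\alpha+1$, let $j=\lfloor(\alpha+\mu)/2\rfloor$ and scan from $j$, stopping at the first center or just before $p_\mu$.
\begin{itemize}
\item If no center is found, set $\mu=j$.
\item If a left center is found in $D_i$, set $\alpha=i$.
\item If a right center is found in $D_i$, set $\gamma=i$ and $\mu=j$.
\end{itemize}
Each case preserves the invariant and halves $\mu-\alpha$, up to rounding. So there are $O(\log K)$ scans, each of cost $O(K)$. At the end $W=\bigcup_{\alpha<i<\gamma}D_i$ is a center-free initial part of a scan, and hence $|W|<K$.

Let $G_W$ consist of $P$ and all edges incident to $W$. It has size $O(K)$. Compute the first and last indices $a,b$ strictly between $\alpha$ and $\gamma$ whose vertices separate $p_0$ from $p_\ell$ in $G_W$, if there are any. We choose $p_\alpha$, $p_\gamma$, and also $p_a$, $p_b$ if they exist.

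Let $x\notin Z$ be a separator of $P$. It separates $p_0$ from $p_\ell$ in $G_W$ too, so its index is strictly between $a$ and $b$. Thus $x$ lies in the connected set $C=\bigcup_{a<i<b}D_i\subseteq W$. An edge leaving $C$ is in $G_W$ and ends on $P$. It cannot end before $p_a$ or after $p_b$, because these two vertices separate $p_0$ from $p_\ell$ in $G_W$. So the only neighbors of $C$ are $p_a$ and $p_b$.

Every skeleton vertex off $P$ is joined to a leaf of $T$, and hence to a center, by a path avoiding $P$. Since $C$ is center-free, it contains no such vertex, and so it contains no vertex of $Z$. Therefore $C$ is a component of $G-Z$. Finally, $x$ separates $p_a$ from $p_b$ in $G$, so $C$ is local.
\end{proof}

\begin{lemma}\label{lem:mainblock}
Let $C$ be a component of $G-Z$ that is not local. Then the edges between $C$ and $Z$ lie in one block, the \emph{main block} of $C$. This block contains every path between two distinct vertices of $Z$ that has a nonempty set of inner vertices, all in $C$.
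\end{lemma}

\begin{proof}
By Lemma~\ref{lem:enclose} and~\eqref{eq:sep}, no inner vertex of such a path separates its ends. A path whose edges lie in more than one block has an inner vertex that does, so each such path lies in one block. Any two edges between $C$ and $Z$ extend through $C$ to such a path or to a cycle.
\end{proof}

\subsection{Labels and Queries}

Build a connectivity oracle for $G-Z$, with fresh randomness, and query it at every neighbor of $Z$. This yields the graph $G^*$ obtained by contracting each component of $G-Z$ adjacent to $Z$ to a single node. The edges of $G^*$ are the $O(|S|)$ edges incident to $Z$. We write down $G^*$ and compute its blocks.

A component adjacent to $Z$ is local exactly when it has fewer than $K$ vertices and every block of $G^*$ at its node has only two vertices. We test this with one truncated BFS per node and record the answer. A component not adjacent to $Z$ is a center-free component of $G$, so it is local.

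Call an edge \emph{stored} if it is incident to $Z$ and not to a local component. Let $\sim$ be the equivalence relation on stored edges generated by (i) lying in the same block of $G^*$, and (ii) being incident to the same component of $G-Z$.

\begin{lemma}\label{lem:stored}
Two stored edges are in the same block of $G$ if and only if they are related by $\sim$.
\end{lemma}

\begin{proof}
A cycle of $G^*$ lifts to a cycle of $G$, so rule (i) is sound. Rule (ii) is sound by Lemma~\ref{lem:mainblock}.

Conversely, take a cycle of $G$ through two stored edges. It avoids all local components, so its edges incident to $Z$ are stored. Consider two of these that are consecutive along the cycle. If the part of the cycle between them lies in a component of $G-Z$, rule (ii) applies. Otherwise they meet at some $z\in Z$. Their other ends are then connected in $G-z$, and hence in $G^*-z$, so rule (i) applies.
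\end{proof}

We store a label for each class of $\sim$, and record it with the edges of the class and with the non-local components incident to them. A block containing a stored edge has that edge's label. Any other block is labeled by its smallest edge. Whenever a query has computed a block explicitly, it can therefore return the label in $O(K)$ operations.

\paragraph{Querying an edge.}
If $e$ is stored, return its label. Otherwise use the oracle for $G-Z$ to find the component $C$ incident to $e$. If $C$ is local, compute the block of $e$ explicitly.

In the remaining case $C$ is not local and contains both endpoints of $e$. For each endpoint $u$, let $P=(p_0,\dots,p_\ell)$ be its center path with respect to $S$. Scan from $0$ for at most $K$ vertices, looking for an index $1\le i\le\ell$ such that $Y=D_0\cup\dots\cup D_{i-1}$ has no neighbor $p_j$ with $j>i$. If one is found, then $Y$ is a component of $G-p_i$ containing $u$. The block of $e$ then consists of edges incident to $Y$, and we compute it explicitly. If both searches fail, we return the label of the main block of $C$.

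To justify the last case, suppose that an endpoint $u$ lies in a center-free component of $G-x$ for some vertex $x$. Then $x=p_i$ for some $i\ge1$. The set $D_0\cup\dots\cup D_{i-1}$ lies in that component, so it has no neighbor $p_j$ with $j>i$ and has fewer than $K$ vertices. The search from $u$ would therefore succeed.

So if both searches fail, no single vertex meets all paths from the endpoints of $e$ to $Z$. By Menger's theorem there are two vertex-disjoint paths from the endpoints of $e$ to $Z$. Together with $e$ they contain a path as in Lemma~\ref{lem:mainblock} that passes through $e$. Hence $e$ is in the main block.

\medskip
A query takes $O(K)$ operations. The construction consists of two calls to Theorem~\ref{thm:cc}, plus $O(|S|K\log K)$ operations and $O(|S|)$ writes. This proves Theorem~\ref{thm:main} for bounded-degree graphs.

\section{Unbounded-Degree Graphs}\label{sec:unbounded}

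Let $G^\circ$ be obtained by replacing each vertex $v$ by a cycle on $\max(3,\deg v)$ nodes $(v,j)$, with the $j$th edge of $v$ attached to $(v,j)$. It has maximum degree three and $O(m)$ nodes. We can enumerate its nodes and list their neighbors in $O(1)$ time each without storing anything, which is all the access that Theorem~\ref{thm:cc} and Section~\ref{sec:biconn} need.

The components of $G^\circ$ correspond to those of $G$, and the two graphs have the same bridges. In a graph of maximum degree three, two blocks that are not bridges cannot share a vertex. So two vertices of $G$ are 2-edge-connected exactly when their cycles lie in the same block of $G^\circ$. This completes the proof of Theorem~\ref{thm:main}.

Splitting a vertex can destroy an articulation point. For example, split the common vertex of two triangles so that each half keeps one edge from each triangle. For this reason we claim vertex biconnectivity only for bounded degree.

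\section{Connectivity in Subpolynomial Space}\label{sec:space}

We now prove Theorem~\ref{thm:space}. Take $K=2^{\lceil(\log n)^{2/3}(\log\log n)^{1/3}\rceil}$ and $\Delta=3$ in Section~\ref{sec:shortcuts}. With this choice $\Oh$ also hides all powers of $\log n$. The main step shrinks a graph by almost a factor $K$, while making access to it only about $K$ times slower.

\begin{lemma}[implicit contraction]\label{lem:contract}
Let $G$ have maximum degree three and $O(\log n)$-bit vertex names, and let it be given by an oracle for adjacency lists. Let $s,t$ be vertices, and suppose that the component of $s$ has $N\ge K$ vertices. In $K^{O(1)}$ time we can draw a description of a graph $G'$ of maximum degree three, with names $O(\log K)$ bits longer, and of two vertices $s',t'$. These are connected only if $s,t$ are. With probability $1-O(1/\log n)$:
\begin{enumerate}
\item[(i)] if $s,t$ are connected, then so are $s',t'$;
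\item[(ii)] the component of $s'$ has $\Oh(N/K)$ vertices;
\item[(iii)] each adjacency list in that component can be computed with $\Oh(K)$ operations and oracle calls.
\end{enumerate}
\end{lemma}

\subsection{Trails}

Let $H$ be a simple graph of maximum degree at most $D$, with a set $R$ of \emph{roots}. Replace each edge by $M$ arcs in each direction. A \emph{routing} assigns to each vertex a bijection from its incoming arcs to its outgoing arcs. A \emph{trail} begins with an arc leaving a root and follows the bijections until it enters a root. Trails are arc-disjoint, and each can be retraced from its last arc. Arcs on no trail form closed loops.

Under a random routing a trail is not a random walk, because it cannot reuse arcs. The next lemma takes the place of the resistance argument. Its proof reveals the routing once forward and once backward.

\begin{lemma}\label{lem:cross}
Let $A\subseteq R$, and let $v_0,\dots,v_\ell$ be a path in $H$ with $\ell\ge2$, $v_0\in A$, $v_\ell\in R\setminus A$, and no root among its inner vertices. Choose the bijections independently and uniformly. With probability at least $1-4\ell DMe^{-M/(2\ell^2)}$, some trail through an inner vertex of the path has exactly one end in $A$.
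\end{lemma}

\begin{proof}
Call an arc \emph{red} if it is on a trail starting in $A$, and \emph{blue} if it is on a trail ending in $A$. Put $\epsilon=1/(2\ell)$.

Reveal the trails starting in $A$ one after another. Whenever a trail enters a non-root, it leaves by a uniformly random unused arc. Equivalently, each non-root orders its outgoing arcs uniformly at random in advance and uses them in that order. So the red arcs leaving an inner vertex $v_j$ form a prefix of a uniformly random order.

Consider a prefix of fixed length, containing a fraction $\phi$ of the arcs leaving $v_j$. The $M$ arcs to $v_{j+1}$ occupy a random sample of the positions, drawn without replacement. By Hoeffding's inequality~\cite{hoeffding}, the fraction of them in the prefix differs from $\phi$ by more than $\epsilon$ with probability at most $2e^{-2\epsilon^2M}$. A union bound over the at most $DM$ prefix lengths shows that the following fails with probability at most $2DMe^{-2\epsilon^2M}$.
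\begin{quote}
The red fraction of the arcs from $v_j$ to $v_{j+1}$ is within $\epsilon$ of the red fraction of all arcs leaving $v_j$.
\end{quote}
The inverse bijections are also independent and uniform. Revealing the trails that end in $A$ backward gives the same bound for the following statement.
\begin{quote}
The blue fraction of the arcs from $v_{j-1}$ to $v_j$ is within $\epsilon$ of the blue fraction of all arcs entering $v_j$.
\end{quote}
With the probability claimed in the lemma, both statements hold at every inner vertex.

Suppose that they hold, but that no trail through an inner vertex has exactly one end in $A$. Then an arc incident to an inner vertex is red if and only if it is blue. Let $x_j$ be the red fraction of the arcs from $v_{j-1}$ to $v_j$. We have $x_1=1$, since these arcs leave $A$, and $x_\ell=0$, since those arcs are not blue. At an inner vertex $v_j$, equally many red arcs enter and leave, so $|x_{j+1}-x_j|\le2\epsilon$. This gives $1\le2\epsilon(\ell-1)<1$, a contradiction.
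\end{proof}

\subsection{Contraction}

\begin{proof}[Proof of Lemma~\ref{lem:contract}]
The construction is local, so the analysis may be restricted to the component of $s$. Note that $N\le n^{O(1)}$.

All random choices are made by independent polynomials of degree less than $K^2$, with uniform coefficients over a prime field whose size is a large power of $n$. The values of each are uniform and $K^2$-wise independent. Kedlaya and Umans~\cite{ku} show that, for any fixed $\delta>0$, a polynomial of degree $d$ over a field $\mathbb F$ can be preprocessed in time $d^{1+\delta}\log^{1+o(1)}|\mathbb F|$ so that an evaluation takes time $\log^{O(1)}d\cdot\log^{1+o(1)}|\mathbb F|$. Thus a hash value costs $\Oh(1)$. The description of $G'$ consists of $O(\log n)$ preprocessed polynomials. Sampling probabilities are rounded up to multiples of $1/|\mathbb F|$, and $c_1$ is a large constant.

\emph{A sparse shortcut graph.}
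Let $T_0=V$. For $1\le i<L$, put each vertex in $T_i$ with probability $\min(1,c_1\ln n/K_i)$. Join $u$ and $v$ in $H$ if, for some $1\le i\le L$, they are $i$-mutual and both lie in $T_{i-1}$. The sampling is fully independent within any set of $K$ vertices. So \whp{}, for all $v$ and $1\le i\le L$, the set $N_{i-1}(v)$ meets $T_{i-1}$ and the set $N_i(v)$ has $O(g\log n)$ vertices of $T_{i-1}$. Then $H$ is a shortcut graph of maximum degree at most $D=\Oh(1)$.

Give $v$ the \emph{weight} $w(v)=\max\{K_i:1\le i\le L,\ v\in T_{i-1}\}$, which lies between $g$ and $K$. The neighbors of $v$ in $H$ can be listed by $\Oh(1)$ searches of size at most $w(v)$. Also $\mathbb E[w(v)]=O(Lg\log n)=\Oh(1)$.

\emph{Roots.}
Make $s$ and $t$ roots, and make each other vertex $v$ a root with probability $\min(1,c_1w(v)\ln n/K)$. Then \whp{} every $N_L(v)$ contains a root. The expected number of roots is $\Oh(N/K)$. By Markov's inequality there are $\Oh(N/K)$ roots with probability $1-1/\log n$.

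\emph{The graph $G'$.}
Let $M=\Theta(h^2\log n)$ with a large constant, and draw $\tau=\Theta(\log n)$ routings of $H$, each from its own polynomial. At each vertex, the incoming arcs in order of name are matched to the outgoing arcs in order of hash value, with ties broken by name. Call a trail \emph{light} if its distinct inner vertices have total weight at most $K$.

A root has one \emph{port} for each pair of a routing and an incident arc, and one extra port. The vertices of $G'$ are the ports. The ports of each root are joined in a cycle, and each light trail joins its two end ports. Let $s',t'$ be the extra ports of $s,t$. Then $G'$ has maximum degree three, and its paths correspond to walks in $G$. Since $H$ always has degree at most $LK$, a port is named by its root and $O(\log K)$ more bits. Each root has $O(\tau DM)=\Oh(1)$ ports, which gives (ii).

To list the neighbors of a port, we trace its trail, forward or backward, until we reach a root or the weight exceeds $K$. A vertex $v$ is entered at most $DM$ times, and each entry costs $\Oh(w(v))$. This gives (iii).

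\emph{Trails are light.}
Given $H$ and the roots, let $\eta$ be the probability that a truly uniform routing has a trail that is not light. To bound $\eta$, fix $H$ and a routing first and choose the roots afterward. From any arc, follow the routing until the distinct vertices entered have total weight above $K$, if this ever happens. These are at most $K$ vertices, and the probability that none is a root is at most $n^{-c_1}$. Hence the expectation of $\eta$ over the roots is at most $NDMn^{-c_1}$, and \whp{} $\eta\le1/4$. Fix such $H$ and roots.

\emph{Connectivity is preserved.}
Let $A$ be a fixed nonempty proper subset of the roots in the component of $s$. We claim that one hashed routing has a light trail with exactly one end in $A$ with probability at least $1/2$.

Some edge of $G$ has one endpoint whose first root in BFS order is in $A$, and one whose first root is not. By Lemma~\ref{lem:hops}, a shortest path in $H$ from $A$ to the other roots has length $\ell\le2h+1$. If $\ell=1$, a single arc is the required trail.

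Otherwise, let $\mathcal X$ be the event that some light trail through an inner vertex of this path has exactly one end in $A$. For a truly uniform routing, Lemma~\ref{lem:cross} and $\eta\le1/4$ give $\Pr[\mathcal X]\ge3/4-o(1)$. The same holds for fully independent hash values, since a tie has probability $o(1)$.

We can decide $\mathcal X$ by tracing in both directions from each of the at most $\ell DM$ arcs that leave inner vertices. A trace stops when it reaches a root, closes a loop, or exceeds weight $K$. This examines $\Oh(K)\le K^2$ hash values, chosen adaptively. The outcome of such a procedure has the same distribution under $K^2$-wise independence as under full independence, which proves the claim.

Now add the light trails of the $\tau$ routings one routing at a time. The classes of roots formed so far are independent of the next routing. So each class that is not yet the whole set is merged with probability at least $1/2$, and the expected number of such classes falls by a factor $3/4$. After $\tau$ routings all roots in the component of $s$ are connected \whp{}. This gives (i).
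\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:space}]
Let $G_0=G^\circ$, which has $n_0=O(m)$ nodes, and let $s_0,t_0$ be nodes on the cycles of $s,t$. For $j=0,1,\dots$, run BFS in $G_j$ from $s_j$ for up to $K$ vertices. If the search exhausts the component, report whether it contains $t_j$. Otherwise obtain $G_{j+1},s_{j+1},t_{j+1}$ from Lemma~\ref{lem:contract}.

Let $\beta=\Oh(1)$ bound the hidden factors in the lemma. Suppose that all applications succeed and that the process ends at $G_J$ with $J\ge1$. Then $K\le n_0(\beta/K)^{J-1}$. Hence $K^J\le n_0\beta^J$ and $J=O(\log n/\log K)$. In particular, names keep length $O(\log n)$.

An adjacency list of $G_j$ costs $O((\beta K)^j)$, so the total time is at most
\[
K^{O(1)}(\beta K)^J\le n_0\,K^{O(1)}\beta^{2J}=m\cdot2^{O\left(\log K+\log n\sqrt{\log\log K/\log K}\right)}=m\cdot\Gamma .
\]
Each of the $J$ levels of the recursion holds $K^{O(1)}$ words, so the space is at most $\Gamma$.

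A run that exceeds these bounds on depth, time or space is stopped and reports ``not connected''. The answer ``connected'' is always right, and a run errs with probability $O(J/\log n)=o(1)$. Repeating $O(\log n)$ times gives the theorem.
\end{proof}

\section{Conclusion}

For undirected connectivity, a polynomial saving in writes or in space costs only a subpolynomial factor in time. Several questions remain. The factor $\log n$ in Theorem~\ref{thm:main} comes from repeating the sweeps until no connection is missed. A cheap way to certify the result might remove it, and so extend the improvement to small $\omega$ and make the oracles Las Vegas. We also do not know how to handle articulation points at unbounded degree within our bounds, or whether almost linear time is possible in polylogarithmic space.

\appendix
\section{The Query Time Cannot Be Much Smaller}\label{sec:lower}

The following is a standard type of argument for data structures that keep their input; compare G\'al and Miltersen~\cite{gm}.

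\begin{proposition}
Suppose that an oracle for $n$-vertex graphs of maximum degree two consists of the words stored by $W\ge1$ expected writes. Suppose that it answers each connectivity query correctly with probability at least $7/8$ after reading at most $Q$ adjacency entries, where $1\le Q\le n/32$. Then $WQ=\Omega(n/\log n)$.
\end{proposition}

\begin{proof}
Let $\ell=8Q$ and take $B=\lfloor n/(2\ell+2)\rfloor\ge1$ disjoint gadgets. A gadget has $\ell+1$ columns of two vertices. Consecutive columns are joined by a straight or a crossed matching, according to an independent uniform bit. List left neighbors first, so that each adjacency entry depends on only one bit. A query on the top vertices of the first and last columns reveals the parity of the gadget's bits.

Independently of everything else, mark one random bit in each gadget. A given query reads an entry depending on a marked bit with probability at most $Q/\ell=1/8$. So from the oracle, the marked positions and the unmarked bits, we can guess each marked bit with error at most $1/4$. By Fano's inequality the oracle has entropy $\Omega(B)=\Omega(n/Q)$. Its addresses and contents are described by $O(W\log n)$ bits in expectation.
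\end{proof}

\end{document}
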